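\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\title[Failure of Fick's law for the wind-tree model]{Failure of Fick's law for the Ehrenfest wind-tree model with overlapping trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the planar wind-tree model with Poisson distributed, overlapping squares at an arbitrary fixed density. We prove that the probability of escaping from a bounded source to distance $R$ is $o(1/\log R)$, and that the time spent near the starting point up to time $t$ is much larger than $\log t$. Hence Fick's law cannot hold with a positive diffusion coefficient. This establishes, for stationary transport from a localized source, the abnormal diffusion predicted by Hauge and Cohen in 1969.
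\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic question of nonequilibrium statistical mechanics is whether the transport laws suggested by kinetic theory survive at a fixed positive density, where recollisions are no longer negligible. For independent particles among fixed obstacles the law in question is Fick's law,
\begin{equation}\label{FL}
J=-D\,\nabla\rho,\qquad D>0,
\end{equation}
relating the stationary current $J$ to the density $\rho$. One of the oldest models in which it can be tested is the wind-tree model of P.\ and T.\ Ehrenfest \cite{EE}. Parallel squares, the trees, are placed at random in the plane, and a point particle moves among them in the four diagonal directions.

Hauge and Cohen \cite{HC} found that the answer should depend on whether the trees may overlap. Two overlapping trees form a concave right angle. A particle which falls close to its vertex is sent back along a nearby parallel line, and it retraces its past for a long time. Their resummation of the density expansion indicates that, because of these events, $D=0$ however small the density is. The prediction was supported by the simulations of Wood and Lado \cite{WL}. Van Beijeren and Hauge \cite{BH} then argued that the mean square displacement grows like a power of time smaller than one. These arguments are not rigorous.

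In this paper we prove that \eqref{FL} fails for Poisson trees at every density. We use a bounded source and an absorbing boundary at distance $R$. In the plane \eqref{FL} gives this arrangement a resistance $(2\pi D)^{-1}\log R$, up to a bounded term. We show that the resistance divided by $\log R$ tends to infinity. We do not obtain the law of the mean square displacement.

The rigorous results on the random model have concerned vanishing density. Gallavotti \cite{G} derived the linear Boltzmann equation. Lutsko and T\'oth \cite{LT} proved an invariance principle in three dimensions, when the density tends to zero as time diverges. Retracing disappears in these limits. We know of no published theorem on transport among Poisson trees at a fixed density below the percolation threshold; see \cite{DHV} for an account of the subject.

Much more is known for other arrangements of the trees. The periodic model has diffusion exponent $2/3$ \cite{DHL} and is recurrent \cite{AH} in almost every direction. For periodic obstacles, concave corners have been used to lower the exponent \cite{DZ} and to prove recurrence \cite{FH}. Ergodicity holds for Baire generic configurations \cite{MT}. These methods do not apply to a Poisson configuration.

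The paper is organized as follows. The results are stated in Section \ref{sec2}. In Section \ref{sec3} they are reduced to four propositions.

In Section \ref{sec4} we enlarge the system by one layer at a time. This is the invariant imbedding of transport theory \cite{BW}. A pair of trees in the new layer sends the outgoing particles back along one another's paths. This bounds the current by $C/\log R$, through a summation like that of Nash-Williams \cite{NW}. We then show that the loss of current is much larger if the old part of the system contains enough retracing beams, which we call windows.

The main difficulty is to produce the windows. A planar trajectory comes back many times to the same place, so a concave corner can be put on its way only at a first visit, and first visits are rare. We therefore argue by contradiction. If the current is of order $1/\log R$, the first visits yield a fraction of order $1/k$ of the expected number of windows at the $k$-th length scale. This is just enough, because $\sum 1/k$ diverges. The construction is carried out in Section \ref{sec5}. It relies on a second moment estimate similar to those relating connection probabilities to electrical networks \cite[Ch.~5]{LP}.

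\section{The model and main results}\label{sec2}

Let $\omega$ be a Poisson process in $\R^2$ with intensity $\lambda>0$. Each point $c\in\omega$ is the centre of a tree $c+[-\frac12,\frac12]^2$. The trees may overlap, and a point which lies in no tree is called vacant. A particle moves freely in the vacant set with velocity in $\{-1,1\}^2$. The first component of the velocity changes sign when the particle hits a vertical side, and the second one when it hits a horizontal side.

All distances are taken in the maximum norm, so the speed is one. We set $\Lambda_R=[-R,R]^2$. We denote by $q(t)$ the position of the particle which starts from the origin with velocity $(-1,-1)$. If the origin is vacant, $q(t)$ is almost surely defined for all times.

Fix $r\geq100$ and consider the square $Q=[0,2r]\times[-r,r]$. The particle leaves $Q$ from the midpoint of its left side. Let
\[
\pi(R)=\PP\big(\text{$0$ is vacant and $q(t)$ reaches $\partial\Lambda_R$ before returning to $Q$}\big).
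\]

\begin{theorem}\label{th1}
For every $\lambda>0$,
\[
\lim_{R\to\infty}\pi(R)\log R=0 .
\]
\end{theorem}

The second result concerns the time spent near the starting point.

\begin{theorem}\label{th2}
Let $\lambda>0$ and $r>0$. Conditionally on the origin being vacant,
\[
\frac{1}{\log t}\int_0^t\one\{q(s)\in\Lambda_r\}\,ds\longrightarrow\infty
\]
in probability as $t\to\infty$.
\end{theorem}

\begin{remark*}[Fick's law]
Inject particles at the origin at unit rate, with velocity $(-1,-1)$, and absorb them on $\partial\Lambda_R$. If they are also absorbed when they return to $Q$, the mean stationary current through $\partial\Lambda_R$ is $\pi(R)$. Equation \eqref{FL} would make it of order $D/\log R$.

If there is no absorption in $Q$, the stationary mass in $\Lambda_r$ is the time spent there before reaching $\partial\Lambda_R$. Equation \eqref{FL} would make it of order $D^{-1}\log R$. The exit time is at least $R$, so Theorem \ref{th2} shows that this mass is much larger than $\log R$ for most configurations. Both experiments therefore give $D=0$.

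For comparison, for a planar Brownian motion the quantity in Theorem \ref{th2} has an exponential limit law, with mean proportional to $1/D$ \cite{KR}.
\end{remark*}

\begin{remark*}[What remains open]
The proof gives no rate in either theorem. It does not show that $q(t)/\sqrt t\to0$, nor that the current through a slab of width $L$ is $o(1/L)$. For a deterministic motion these statements do not follow from ours. The exponent of \cite{BH} remains a conjecture.
\end{remark*}

\section{Proofs}\label{sec3}

Here we deduce the theorems from four propositions, which are proved in Sections \ref{sec4} and \ref{sec5}. Unless otherwise indicated, $c$ and $C$ are positive constants depending only on $\lambda$.

A horizontal or vertical segment, with a prescribed velocity, carries the length measure. We call it \emph{flux} and denote it by $|\cdot|$. It is preserved by the motion from one such segment to another and by reversal of the velocity. A \emph{cell} is a segment of length $1/8$ with a prescribed velocity.

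A \emph{singular point} is a corner of a tree or a crossing of the sides of two trees. These points have finite intensity, and the trajectories meeting them have zero flux. As long as no trajectory issued from an interval meets a singular point, these trajectories form a \emph{beam}. They hit the same sides in the same order, their distances at equal times do not exceed the initial ones, and the map to a later segment is an isometry.

Let $D$ be a square or a half-plane with sides parallel to the axes. We denote by $\omega_D$ the configuration of the trees contained in $D$, and by $D^-$ the set of points at distance at least one from the complement of $D$. The other trees are called \emph{fresh}. They are independent of $\omega_D$ and do not meet the interior of $D^-$. We shall often use that
\begin{equation}\label{exit}
\text{in $\omega_D$, a trajectory leaving $D^-$ leaves $D$ within one unit of time.}
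\end{equation}
Indeed, if the right side of $D$ lies on $x=X$, no tree of $\omega_D$ has its left side in $x>X-1$. A particle moving to the right in that region cannot be turned back. The same holds for the other sides.

\medskip
We need regions where the trees can be changed without affecting the trajectories which stay outside. Let $\mathcal W$ be the set of points of $\partial\Lambda_{20}$ with coordinates in $\frac12\Z$, except the points $(-20,y)$ with $|y|<2$. Suppose that $\Lambda_{25}\setminus(-17,17)^2$ contains exactly one centre within distance $1/10$ of each point of $\mathcal W$, and no other centre. If this holds, possibly after a rotation by a multiple of $\pi/2$, we say that there is a \emph{room} at $0$. Rooms at other points are defined by translation. We describe the unrotated case.

The trees of $\mathcal W$ form a wall with a single gap. The \emph{chamber} is the part of the enclosed region with $x>-18$. A trajectory coming through the gap cannot be turned back before the line $x=-18$, and it enters the chamber through $\{-18\}\times[-4,4]$. This segment, with the velocities $(1,\pm1)$, is the \emph{port}; we divide it into cells. The \emph{interior} of the room is the configuration of centres in $(-17,17)^2$. It has no effect on a trajectory until the trajectory enters the chamber. When this happens we say that the room is \emph{visited}.

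An \emph{excursion} is a trajectory which starts from a point of the port with reversed velocity, and is stopped when it enters the chamber again. For a room at $z$, let $\xi_z(R)$ be the flux of the excursions which reach distance $R$ from $z$. Let $\PP^0$, $\EE^0$ refer to $\omega$ conditioned to have a room at $0$, and put
\[
p(R)=\EE^0\,\xi_0(R).
\]

When we count rooms, or sum over them, we only consider those centred on $100\Z^2+\zeta$, where $\zeta$ is uniform in $[0,100)^2$ and independent of $\omega$. They form a stationary point process whose Palm measure is $\PP^0$, with $\zeta=0$. Given all the rest of the configuration, their interiors are independent Poisson processes.

\begin{proposition}\label{prop:log}
\emph{(i)} Let $r\geq100$ and $R\geq 3r/2$. The trajectories which go from $\partial\Lambda_r$ to $\partial\Lambda_R$ without returning to $\Lambda_r$ have expected flux at most $C/\log(R/r)$.

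\emph{(ii)} For $R\geq2$ we have $p(R)\leq C/\log R$ and $\EE^0\xi_0(R)^2\leq C/\log^2R$.
\end{proposition}

We work with the length scales
\[
m_k=16^k,\qquad k\geq2 .
\]
The next proposition says that, if $p(R)$ is as large as Fick's law predicts, the excursions do not visit more rooms than a random walk would.

\begin{proposition}\label{prop:range}
For every $\eta>0$ there is $\Theta>0$ with the following property. Let $R$ be large enough, put
\[
K=\log R,\qquad n_k=\lfloor\Theta m_k^2/K\rfloor,
\]
and assume that $p(R)\geq\eta/K$. Then there are at least $K/24$ values of $k$ with $R^{1/4}\leq m_k\leq R^{1/2}$ such that the excursions from $0$ which leave $\Lambda_{m_k}$ before visiting $n_k$ distinct other rooms have $\EE^0$-expected flux at least $\eta/(2K)$.
\end{proposition}

We now define the windows. Let $H=\{x\leq0\}$, and divide $\partial H$ into the cells $I_j=[j/8,(j+1)/8)$ with velocity $(1,1)$. Let $\gamma_y$ be the trajectory in $\omega_H$ which starts from $(0,y)$ with velocity $(-1,-1)$ and is stopped when it leaves $H$. Fix two parameters $\delta\in\{2^{-3},2^{-4},\dots\}$ and $M\geq1$, and put
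\[
w_k=\delta\,m_k^{-2}.
\]
An interval $(y_0-w_k,y_0+w_k)$ is a \emph{$k$-window} if, for $0<|s|<w_k$,
\begin{itemize}
\item[(a)] $\gamma_{y_0+s}$ leaves $H$ at $(0,y_0-s)$ with velocity $(1,1)$;
\item[(b)] the maximal distance of $\gamma_{y_0+s}$ from $(0,y_0)$ lies in $[m_k/4,3m_k]$.
\end{itemize}
Distinct windows are disjoint, by (a) if they have the same $k$ and by (b) otherwise.

For a cell $I$, let $W_k(I)$ be the number of $k$-windows with centre in $I$. Let $N_k(I)$ be the number of intervals $[iw_k,(i+1)w_k)\subset I$ containing some $y$ for which $\gamma_y$ reaches distance $m_k/10$ from its starting point. A window contains the interval of this grid in which its centre lies. Hence $W_k(I)\leq N_k(I)$.

Measuring distances between cells at their midpoints, let $G_k(I)$ be the event
\begin{equation}\label{G}
\sum_{I':\ \mathrm{dist}(I,I')\leq L}N_k(I')\leq M L\,m_k\qquad\text{for all }1\leq L\leq m_k/100 .
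\end{equation}
It depends only on the trees within distance $m_k/5$ of $I$. Finally we set
\[
X_k(I)=\one_{G_k(I)}\,\frac{W_k(I)}{m_k}\leq M,\qquad S(I)=\sum_{k\geq2}X_k(I).
\]
The variable $X_k(I)$ depends only on the trees within distance $3m_k+2$ of $I$.

\begin{proposition}\label{prop:windows}
If $\limsup_{R\to\infty}p(R)\log R>0$, there are $\delta$ and $M$ such that $\PP(S(I_0)=\infty)>0$.
\end{proposition}

\begin{proposition}\label{prop:loss}
If $\PP(S(I_0)=\infty)>0$ for some $\delta$ and $M$, then $p(R)\log R\to0$.
\end{proposition}

The last two propositions together give
\begin{equation}\label{main}
\lim_{R\to\infty}p(R)\log R=0 .
\end{equation}
To pass from rooms to the theorems we use a simple observation. Let $I$ be a cell on a vertical line, with midpoint $o$ and velocity $(1,\pm1)$. If there is an unrotated room at
\begin{equation}\label{catch}
z(I)=o+(39,\pm19),
\end{equation}
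and no other tree is in the way, all the rays from $I$ go straight through its gap into its chamber.

\begin{proof}[Proof of Theorem \ref{th1}]
Put $Q'=[0,2r]\times[-r+1,r-1]$. Let $Y$ be the set of $y\in[-1,1]$ such that $(0,y)$ is vacant and the trajectory starting there with velocity $(-1,-1)$ reaches $\partial\Lambda_{R-1}$ before returning to $Q'$. By translation invariance $2\pi(R)\leq\EE|Y|$. The set $Y$ depends only on the trees not contained in $Q'$.

Keep only these trees, and follow the trajectories from $Y$ with velocity $(1,1)$. As in \eqref{exit}, at time one they are on $\{1\}\times[-2,2]$, moving to the right. Let $A$ be the set of their arrival points and velocities, so that $|A|=|Y|$.

Fix one of the $64$ cells $I$ of this segment. With probability at least $c(r)>0$, independently of $A$, the trees contained in $Q'$ form the wall of an unrotated room at $z(I)$ and nothing else. On this event the reversed trajectories of $A\cap I$ are excursions from that room which reach distance $R-50$. Therefore $c(r)\,\EE|A\cap I|\leq p(R-50)$. We sum over $I$ and use \eqref{main}.
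\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
By Proposition \ref{prop:log}(i), for almost every $\omega$ the flow is conservative with respect to the Liouville measure.

We first start the particle from the port of a room at $0$, moving outwards. Let $\tau$ be the time of its next exit through the port. The corresponding return map preserves the flux. The flow tubes of length $\tau$ over distinct points of the port are disjoint, and those whose excursion does not reach distance $R\geq25$ lie in $\Lambda_R$. Hence
\[
\EE^0|\{\tau>s\}|\leq p(R)+CR^2/s .
\]
If there are fewer than $j$ exits in $(0,t]$, one of the first $j$ return times exceeds $t/j$. Choose $j=\lceil b\log t\rceil$ with $b$ fixed, and $R=t^{1/4}$. By \eqref{main} the expected flux of such starting points is at most
\[
j\big(p(t^{1/4})+Cj\,t^{-1/2}\big)\longrightarrow0 .
\]
Each exit is followed by a unit of time in $\Lambda_{25}$ without further exits. So the time spent in $\Lambda_{25}$, divided by $\log t$, tends to infinity in measure.

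By translation invariance it suffices to start the particle from a uniform point of $B=\Lambda_{r/2}$, conditioned to be vacant, and to bound from below the time spent in $B$. The trajectories which stay in a given square form an invariant set of finite measure. Birkhoff's theorem thus shows that almost every bounded trajectory from $B$ spends a positive fraction of its time in $B$.

Consider the unbounded trajectories, and let $n$ be a large multiple of $100$. Given $\omega_{\Lambda_n}$, suppose that the trajectory leaves $\Lambda_n$ in this configuration, through a cell $I$. With conditional probability at least $c$, the fresh trees near $I$ form a room placed as in \eqref{catch}, up to a rotation, and the true trajectory enters it. This event depends only on $\omega_{\Lambda_{n+100}}$. By the conditional Borel--Cantelli lemma, almost every unbounded trajectory visits a room whose centre belongs to a fixed countable set.

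Fix such a centre $z$ and a time $T$, and restrict to the trajectories which exit through the port at $z$ before time $T$. The law of the first exit point has bounded density with respect to the flux. By the first part of the proof, the time spent in $z+\Lambda_{25}$, divided by $\log t$, tends to infinity in measure. By Hopf's ratio ergodic theorem \cite{K}, the ratio of this time to the time spent in $B$ has a finite limit for almost every starting point in $B$. Taking the union over $z$ and $T$ concludes the proof.
\end{proof}

\section{Backscattering by a fresh layer}\label{sec4}

\subsection{Reflectors}
Let $I$, $I'$ be cells on the line $x=0$, with velocity $(1,1)$ and midpoints at distance $2d\leq L$. They may coincide. Let $I^+$, $I'^+$ be the concentric intervals of length $1/4$. Given
\[
a\in I^++I'^+,\qquad x_*\in[d+2,d+3],\qquad s,s'\in[-\tfrac18,\tfrac18],
\]
put $y_*=x_*+a/2$. We call the two trees with centres
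\[
(x_*+\tfrac12,\ y_*-d+s),\qquad(x_*-d+s',\ y_*+\tfrac12)
\]
an \emph{$(I,I')$-reflector} with parameter $a$. For other lines and velocities the definition is transported by symmetry.

\begin{lemma}\label{lem:refl}
In the absence of other trees, the ray from $y\in I^+\cup I'^+$, $y\neq a/2$, comes back to the line at $a-y$ with reversed velocity. The two trees lie in $\{x>1\}$. They and the rays stay within distance $L+5$ of the midpoint of $I$.

If a bounded set $U$ contains all the possible positions of the two centres, the probability that the centres in $U$ form an $(I,I')$-reflector with parameter in $da$ is $\kappa\,da$, where $\kappa=\lambda^2e^{-\lambda\,\mathrm{area}(U)}/32$.
\end{lemma}

\begin{proof}
Put $\sigma=|a/2-y|$, so that $|\sigma-d|\leq1/4$. Consider the billiard in the quadrant $\{x\leq x_*,\ y\leq y_*\}$. The ray is reflected at $(x_*,y_*-\sigma)$ and at $(x_*-\sigma,y_*)$, in some order, and returns at $a-y$. These points lie on the left side of the first tree and on the bottom side of the second one. Neither tree meets the interior of the quadrant. The bounds on the positions follow from the definition, and the volume element of the two centres is $\frac12\,dx_*\,da\,ds\,ds'$.
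\end{proof}

In particular, for each cell $J$ of a port, the interior of the room is a $(J,J)$-reflector with parameter in $da$ with probability $\kappa_0\,da$. The constant $\kappa_0>0$ does not depend on $J$. In this case the two trees overlap, and the ray $a/2$ hits the concave corner which they form.

\subsection{Proof of Proposition \ref{prop:log}}
We treat two sources together. The first is $\Lambda_r$, which emits from the vacant part of its boundary with all outgoing velocities. The second is the chamber at $0$, under $\PP^0$, which emits the excursions; in this case we put $r=100$. An emitted trajectory is stopped when it enters the source again.

Let $D\supset\Lambda_{r+2}$ be a square or a half-plane. Let $A_D$ be the set of points and velocities at which the emitted trajectories leave $D$ in the configuration $\omega_D$, and put $F(D)=\EE|A_D|$. By \eqref{exit}, $F(D)$ is also the expected flux of the emitted trajectories which leave $D^-$ in $\omega$. Let $D^{(s)}$ be obtained by moving each side of $D$ outwards by $s$. Then
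\begin{equation}\label{diff}
F(D)-F(D^{(s)})=\EE\big|\{\text{emitted trajectories leaving $D^-$ but not $(D^{(s)})^-$}\}\big| .
\end{equation}

\begin{lemma}\label{lem:layer}
For any division of $\partial D$, with its outgoing velocities, into cells $I$,
\[
F(D)-F(D^{(10)})\geq c\,\EE\sum_I|A_D\cap I|^2 .
\]
\end{lemma}

\begin{proof}
Condition on $\omega_D$ and fix $I$. Consider the event that the fresh centres within distance $7$ of the midpoint of $I$ form an $(I,I)$-reflector. On this event its parameter $a$ has density at least $c$ on $I^++I^+$.

By \eqref{exit}, a trajectory ending in $A_D\cap I$ is outside $D^-$ only within distance one of its exit point. On our event it is therefore the same in $\omega$ and in $\omega_D$. If it exits at $y$, it is sent back at $a-y$. If $a-y\in A_D\cap I$, it then follows in reverse the trajectory which exits at $a-y$, and returns to the source. So it is counted in \eqref{diff}. Integrating over $y$ and $a$ gives $c\,|A_D\cap I|^2$. Different cells correspond to different emitted trajectories, so we may sum over $I$.
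\end{proof}

Put $f(n)=F(\Lambda_n)$ for integers $n\geq r+2$. There are $128n$ cells on $\partial\Lambda_n$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{ric}
f(n)-f(n+10)\geq\frac cn\,\EE|A_{\Lambda_n}|^2\geq\frac cn\,f(n)^2 .
\end{equation}
Hence $1/f(n+10)-1/f(n)\geq c/n$. Summing over $n$ proves (i) and the first bound in (ii).

For the chamber, $|A_{\Lambda_n}|=\xi_0(n-1)\geq\xi_0(R)$ when $n\leq R$. Summing the first inequality of \eqref{ric} over $\sqrt R\leq n\leq R$, we obtain for large $R$
\[
c\,\log R\ \EE^0\xi_0(R)^2\leq10f(\lceil\sqrt R\rceil)\leq C/\log R .
\]
For bounded $R$ it is enough to note that $\xi_0\leq16$. \qed

\subsection{Proof of Proposition \ref{prop:loss}}
The source is the chamber at $0$, so that $f(n)=p(n-1)$. Fix $\ep>0$.

The sequence $S(I_j)$ is stationary and ergodic. Hence there is an integer $L\geq1$ such that, with probability larger than $1-\ep$, some cell within distance $L$ of $I_0$ has $S=\infty$. Choose $k_0$ with $m_{k_0}\geq100L$. Let $b$ be a large number, to be fixed below. There is $k_1\geq k_0$ such that, with probability larger than $1-\ep$, some cell $I'$ within distance $L$ of $I_0$ satisfies
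\begin{equation}\label{good}
\sum_{k=k_0}^{k_1}X_k(I')\geq b .
\end{equation}
This event depends only on the trees within distance $4m_{k_1}$ of $I_0$.

Let $n$ be large and let $I$ be a cell of $\partial\Lambda_n$ at distance more than $5m_{k_1}$ from the corners. Near $I$ the configuration $\omega_{\Lambda_n}$ has the law of $\omega_H$ near $I_0$, up to a symmetry of the model. We call $I$ \emph{good} if the corresponding event occurs. All other cells, including those near the corners, are bad. For large $n$ the expected number of bad cells is at most $256\,\ep n$.

Condition on $\omega_{\Lambda_n}$. Let $I$ be good, choose $I'$ as in \eqref{good}, and write $A=A_{\Lambda_n}\cap I$. Suppose that the fresh centres within distance $L+7$ of the midpoint of $I$ form an $(I,I')$-reflector. On this event its parameter $a$ has density at least $c(L)>0$ on $I^++I'^+$.

Take a $k$-window with centre $y_0\in I'$ and $k_0\leq k\leq k_1$. Let $y\in A$ be such that $a-y=y_0+s$ with $0<|s|<w_k$. The trajectory which exits at $y$ is sent into the window. It comes out at $y_0-s$, meets the reflector again, and is sent back at
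\[
a-(y_0-s)=y+2s .
\]
By \eqref{exit} the other fresh trees do not interfere. Indeed, the passage through the window is in $\Lambda_n^-$ except during its first and last unit of time. If $y+2s\in A$, the trajectory returns to the source without leaving $\Lambda_{n+L+9}$.

The measure of these pairs $(y,a)$ is
\begin{equation}\label{pairs}
\tfrac12\big|\{(y,y')\in A^2:\ |y-y'|<2w_k\}\big| .
\end{equation}
The reversed trajectories of $A$ go all the way to the source. So $A$ is covered by $N_k(I)$ intervals of length $w_k$, and by the Cauchy--Schwarz inequality \eqref{pairs} is at least $|A|^2/(2N_k(I))$. If $X_k(I')>0$, then $N_k(I)\leq MLm_k$ by \eqref{G}.

Different windows are disjoint, and therefore give disjoint sets of pairs $(y,a)$. Summing over the windows and over the good cells, and using \eqref{diff} and \eqref{good}, we find
\[
f(n)-f(n+L+10)\geq\frac{c(L)\,b}{2ML}\ \EE^0\sum_{I\text{ good}}|A_{\Lambda_n}\cap I|^2 .
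\]
We fix $b$ so that the factor on the right is at least $(L+10)/\ep$.

We now split $f(n)$ into the contributions of the good and of the bad cells, and apply the Cauchy--Schwarz inequality to each. For the bad cells we use Lemma \ref{lem:layer}. This gives
\[
f(n)^2\leq C\ep\,n\left(\frac{f(n)-f(n+L+10)}{L+10}+\frac{f(n)-f(n+10)}{10}\right),
\]
with $C$ independent of $\ep$. Summing over $N\leq n<2N$ and using that $f$ is nonincreasing, we get for all large $N$
\[
f(4N)^2\leq C\ep\,\big(f(N)-f(4N)\big).
\]
We may assume that $f$ never vanishes. If $f(N)\leq2f(4N)$, the last inequality yields
\[
\frac1{f(4N)}-\frac1{f(N)}\geq\frac1{2C\ep}.
\]
Otherwise this difference is at least $1/(2f(4N))$, which diverges by Proposition \ref{prop:log}. As $\ep$ is arbitrary, $1/f(4^{j+1})-1/f(4^j)\to\infty$. By monotonicity $f(n)\log n\to0$. \qed

\section{The retracing trajectories}\label{sec5}

\subsection{Proof of Proposition \ref{prop:range}}
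Let $\mathcal K$ be the set of $k$ with $R^{1/4}\leq m_k\leq R^{1/2}$. It has at least $K/12$ elements for large $R$. Once $\Theta$ is fixed and $R$ is large, we have $R^{1/3}\leq n_k\leq R^{3/2}$ for $k\in\mathcal K$.

For an excursion from $0$, let $\nu$ be the number of distinct other rooms that it visits. Since the rooms lie on a lattice, $\nu>n/2$ implies, for large $n$, that the excursion reaches distance $n^{1/4}$.

\medskip
\noindent\emph{Step 1: long excursions visit many rooms.}
Consider, under $\PP$, the excursions from the rooms $z\in\Lambda_{R/4}$ which reach distance $R$ from $z$ and visit fewer than $n$ other rooms. The first point of such an excursion on $\partial\Lambda_{R/2}$ is the endpoint of a crossing from $\partial\Lambda_{R/3}$. By Proposition \ref{prop:log}(i) these endpoints have expected flux at most $C$.

Each endpoint comes from at most $n$ such excursions. Indeed, $z$ is one of the first $n$ rooms visited by the backward trajectory, and the excursion starts at the first backward visit to $z$. Hence the excursions from $0$ which reach distance $R$ and have $\nu<n$ have $\EE^0$-expected flux at most $Cn/R^2$. For large $R$ and $k\in\mathcal K$ this gives
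\begin{equation}\label{many}
\EE^0|\{\nu\geq n_k\}|\geq\frac{3\eta}{4K}.
\end{equation}

Call $k\in\mathcal K$ \emph{dense} if the excursions which visit $n_k$ distinct other rooms before leaving $\Lambda_{m_k}$ have expected flux at least $\eta/(4K)$. By \eqref{many}, every $k\in\mathcal K$ which is not dense has the property required in the proposition. We shall prove that, for dense $k$,
\begin{equation}\label{return}
\EE^0|\{n_k/2<\nu<2n_k\}|\geq c(\eta)\,\Theta/K^2 .
\end{equation}
These sets are disjoint for different $k$, and they consist of excursions reaching distance $R^{1/12}$. Their total expected flux is thus at most $C/K$. So there are at most $CK/(c(\eta)\Theta)$ dense values of $k$, which is less than $K/24$ if $\Theta$ is large. It remains to prove \eqref{return}. Fix a dense $k$ and write $m=m_k$, $n=n_k$.

\medskip
\noindent\emph{Step 2: the first visits.}
For a room $z\neq0$, consider the excursions from $0$ for which $z$ is the $j$-th distinct room visited, with $n/2<j\leq n$, and which have not left $\Lambda_m$ before that visit. Let $A_z$ be the set of points of the port of $z$ where they first enter. We call the trajectory from $0$ to such a point an \emph{arm}. The set $A_z$ does not depend on the interior of $z$. Since $k$ is dense,
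\[
\EE^0\sum_z|A_z|\geq\frac{\eta n}{8K}.
\]

Call $z$ \emph{tame} if $\xi_z(n^{1/4})\leq b/K$, where $b\geq1$ will be fixed in a moment. To estimate the contribution of the other rooms, we exchange the roles of $0$ and $z$ by translation invariance and reverse the arms. We obtain excursions from $0$ with $\nu>n/2$, each counted at most $n$ times. By Proposition \ref{prop:log}(ii),
\[
\EE^0\sum_{z\text{ not tame}}|A_z|\leq n\,\EE^0\big[\xi_0(n^{1/4})\,\one\{\xi_0(n^{1/4})>b/K\}\big]\leq\frac{Cn}{bK}.
\]
We fix $b=b(\eta)$ so that this is at most $\eta n/(16K)$. At most $Cm^2$ rooms have $A_z\neq\emptyset$, and therefore
\begin{equation}\label{mu}
\mu:=\EE^0\sum_{z\text{ tame}}|A_z|^2\geq\frac{c\,\eta^2n^2}{K^2m^2}.
\end{equation}

\medskip
\noindent\emph{Step 3: the second moment.}
Let $u$ be a point of the port at $0$. We say that $z$ is a \emph{turning room} for $u$ if $z$ is tame and, for some cell $J$ of its port,
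\begin{itemize}
\item the excursion from $u$ first enters $z$ at a point $y\in A_z\cap J$;
\item the interior of $z$ is a $(J,J)$-reflector whose parameter satisfies $a-y\in A_z\cap J$.
\end{itemize}
The excursion then consists of an arm followed by a reversed arm. It visits $z$ exactly once, and it has $n/2<\nu<2n$. Let $Z(u)$ be the number of turning rooms. Integrating over the interior of $z$, we obtain
\[
\EE^0\int Z\,du=\kappa_0\,\EE^0\sum_{z\text{ tame}}\sum_J|A_z\cap J|^2 .
\]
A port has $128$ cells, so this lies between $c\mu$ and $C\mu$.

To bound $\EE^0\int Z^2du$ we count pairs of turning rooms $z,z'$. Call a pair \emph{far} if its distance exceeds $n^{1/4}+100$. The pairs which are not far, including those with $z=z'$, contribute at most $C\sqrt n\,\EE^0\int Z\,du$.

For a far pair, let $A_z^{z'}\subset A_z$ correspond to the arms which do not visit $z'$. Let $C_{zz'}$ be the set of points of the port of $z$ whose excursion visits $z'$ as one of its first $n$ distinct other rooms. By time reversal $|C_{zz'}|=|C_{z'z}|$. The sets $A_z^{z'}$, $A_{z'}^{z}$, $C_{zz'}$, and the tameness of $z$ and $z'$, do not depend on the interiors of $z$ and $z'$.

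Suppose that both rooms are turning for $u$, and that $z$ is visited first. Each of them is visited only once. Hence the excursion enters $z$ in $A_z^{z'}$, leaves it in $C_{zz'}$, and leaves $z'$ in $A_{z'}^{z}$. Given the point of entry into one of these rooms, the point of exit through a reflector has density at most $\kappa_0$. Integrating over the two interiors, we see that the conditional expected flux of such $u$ is at most
\[
\kappa_0^2\,|A_z^{z'}|\,|C_{zz'}|\,|A_{z'}^{z}|\leq\tfrac12\kappa_0^2\,\big(|A_z|^2+|A_{z'}|^2\big)\,|C_{zz'}| .
\]
If $z$ is tame, then
\[
\sum_{z'\text{ far from }z}|C_{zz'}|\leq n\,\xi_z(n^{1/4})\leq bn/K .
\]
So the far pairs contribute at most $Cbn\mu/K$. Since $\sqrt n\leq n/K$ for large $R$, we conclude that $\EE^0\int Z^2du\leq Cbn\mu/K$. By the Cauchy--Schwarz inequality and \eqref{mu},
\[
\EE^0|\{Z>0\}|\geq\frac{c\mu K}{bn}\geq\frac{c\,\eta^2n}{bKm^2}\geq\frac{c(\eta)\,\Theta}{K^2}.
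\]
This proves \eqref{return}. \qed

\subsection{The width of the beams}
Let $\Sigma_k$ be the set of $y$ for which $\gamma_y$ meets a singular point of $\omega_H$ lying in $\{x\geq-3m_k\}$. At most four trajectories issue from a singular point, and each of them leaves $H$ at most once. By invariance under vertical translations,
\begin{equation}\label{sigma}
\Sigma_k\text{ has intensity at most }Cm_k .
\end{equation}

\begin{lemma}\label{lem:G}
For all $k$ we have $\PP(G_k(I_0)^c)\leq C/(\delta M)$.
\end{lemma}

\begin{proof}
Write $m=m_k$, and let $E$ be the set of $y$ for which $\gamma_y$ reaches distance $m/20$ from its starting point. We claim that $\EE|E\cap I_0|\leq C/m$. We may assume that $m$ is large.

Put $r=m/50$. If $y\in E$ and $|y|\leq m/100$, then $\gamma_y$ contains a crossing from $\partial\Lambda_r$ to $\partial\Lambda_{3r/2}$. By \eqref{exit} its first such crossing lies in $H^-$, so it is also a trajectory in $\omega$. Distinct $y$ give distinct crossings. Proposition \ref{prop:log}(i) thus gives $\EE|E\cap[-m/100,m/100]|\leq C$, and the claim follows by stationarity.

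An interval counted by $N_k(I_0)$ either contains a point of $\Sigma_k$, or travels as a beam and is contained in $E$. By \eqref{sigma},
\[
\EE N_k(I_0)\leq Cm+\frac{C}{m\,w_k}\leq\frac{Cm}{\delta}.
\]
The lemma follows from the maximal ergodic inequality \cite{K} for the stationary sequence $N_k(I_j)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:windows}}
By assumption there is $\eta>0$ such that $p(R)\geq\eta/\log R$ for arbitrarily large $R$. Take $\Theta$ from Proposition \ref{prop:range}. Fix such an $R$, put $K=\log R$, and let $\mathcal K'$ be the set of values of $k$ provided by that proposition. Then $K/24\leq\#\mathcal K'\leq K$. We shall find $\delta$, $M$ and $c_*>0$, independent of $R$, such that
\begin{equation}\label{block}
\PP\Big(\sum_{k\in\mathcal K'}X_k(I_0)\geq c_*\Big)\geq c_* .
\end{equation}
The smallest element of $\mathcal K'$ diverges with $R$. Hence, with probability at least $c_*$, the event in \eqref{block} occurs along infinitely many disjoint sets $\mathcal K'$, and then $S(I_0)=\infty$.

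\medskip
\noindent\emph{Step 1: beams from the boundary to a room.}
For $k\in\mathcal K'$, let $\mathcal Z_k$ be the set of rooms $z=(-h,y_z)$ with $m_k/2\leq h\leq m_k$ and $|y_z|\leq3m_k$. These sets are disjoint, and $\#\mathcal Z_k\leq Cm_k^2$.

For $z\in\mathcal Z_k$, let $Y_z$ be the set of $y\in I_0$ with the following property. The trajectory $\gamma_y$ visits $z$; until then it stays within distance $2m_k+2$ of its starting point; and its part in $H^-$ visits at most $n_k$ distinct rooms until then, $z$ included.

By symmetry, a quarter of the expected flux in Proposition \ref{prop:range} leaves $\Lambda_{m_k}$ through the right side. Let $h\in[m_k/2,m_k]$, and keep only the trees contained in $\{x\leq h\}$. By \eqref{exit} these excursions reach the line $x=h$, within one unit of time after reaching $x=h-1$. By the symmetry $y\to-y$, half of their expected flux arrives with velocity $(1,1)$. Reversing them and applying Campbell's formula to the rooms, we get
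\[
\EE\sum_{z\in\mathcal Z_k}|Y_z|\geq c_1\,m_k/K,
\]
where $c_1>0$ depends only on $\lambda$ and $\eta$.

Let $Y_z^*$ be the set of $y\in Y_z$ such that the trajectories $\gamma_{y'}$ with $|y'-y|<w_k$ form a beam until they enter the chamber of $z$. This set does not depend on the interior of $z$. A point of $Y_z\setminus Y_z^*$ is within distance $w_k$ of $\Sigma_k$, and each $y$ belongs to at most $n_k$ of the sets $Y_z$. By \eqref{sigma},
\[
\EE\sum_{z\in\mathcal Z_k}|Y_z\setminus Y_z^*|\leq C\,n_k\,m_k\,w_k\leq C\,\Theta\,\delta\,m_k/K .
\]
We fix $\delta$ so small that
\begin{equation}\label{first}
\EE\sum_{z\in\mathcal Z_k}|Y_z^*|\geq\frac{c_1m_k}{2K}.
\end{equation}

\medskip
\noindent\emph{Step 2: a mean square bound.}
Let $\beta_z$ be the flux of all $y\in I_0$ for which $\gamma_y$ visits $z$, so that $|Y_z^*|\leq\beta_z$. By time reversal, $\beta_z=|A_H\cap I_0|$ for the source given by the chamber of $z$.

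Let $F_h$ denote $F(\{x\leq h\})$ for the chamber at $0$, and put $h_0=R^{1/4}/2$. Campbell's formula, Lemma \ref{lem:layer} and Proposition \ref{prop:log}(ii) give
\begin{equation}\label{L2}
\EE\sum_{k\in\mathcal K'}\sum_{z\in\mathcal Z_k}\beta_z^2\leq C\int_{h_0}^\infty(F_h-F_{h+10})\,dh\leq C\,p(h_0-1)\leq\frac CK .
\end{equation}
Put
\[
V_k=\frac1{m_k}\sum_{z\in\mathcal Z_k}\beta_z,\qquad V=\sum_{k\in\mathcal K'}V_k .
\]
Since $V_k^2\leq C\sum_{z\in\mathcal Z_k}\beta_z^2$, we have $\sum_k\EE V_k^2\leq C/K$. Write $G_k=G_k(I_0)$. The Cauchy--Schwarz inequality and Lemma \ref{lem:G} yield
\begin{equation}\label{V}
\EE V^2\leq C,\qquad\sum_{k\in\mathcal K'}\EE\big[\one_{G_k^c}V_k\big]\leq\frac{C}{\sqrt{\delta M}} .
\end{equation}

\medskip
\noindent\emph{Step 3: the windows.}
For $z\in\mathcal Z_k$, let $\Xi_z$ be the number of cells $J$ of its port with the following property. The interior of $z$ is a $(J,J)$-reflector, with a parameter $a$ such that $a/2\in J$ is the point of entry of $\gamma_{y_0}$ for some $y_0\in Y_z^*$. Then
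\begin{equation}\label{cond}
\EE\big[\Xi_z\,\big|\,\text{everything but the interior of }z\big]=2\kappa_0|Y_z^*| .
\end{equation}

For such a $y_0$ and $0<|s|<w_k$, the trajectory $\gamma_{y_0+s}$ enters the chamber at $a/2\pm s$. It is sent back at $a/2\mp s$, and then follows $\gamma_{y_0-s}$ in reverse. So $y_0$ is the centre of a $k$-window. Different pairs $(z,J)$ give different centres, because $\gamma_{y_0}$ ends at the concave corner inside $z$. Therefore
\[
\widetilde X_k:=\frac{\one_{G_k}}{m_k}\sum_{z\in\mathcal Z_k}\Xi_z\leq X_k(I_0)\leq M .
\]
Put $\widetilde X=\sum_{k\in\mathcal K'}\widetilde X_k$.

The event $G_k$ does not depend on the interiors of the rooms of $\mathcal Z_k$. By \eqref{cond}, \eqref{first} and \eqref{V},
\[
\EE\widetilde X\geq2\kappa_0\Big(\frac{c_1}{48}-\frac{C}{\sqrt{\delta M}}\Big).
\]
We fix $M$ so large that $\EE\widetilde X\geq c_2:=\kappa_0c_1/48$.

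The variable $\widetilde X_k$ depends only on $\zeta$ and on the trees in $\Lambda_{4m_k}$. For $l>k$ the rooms of $\mathcal Z_l$ are centred at distance at least $8m_k$ from the origin. So \eqref{cond} gives $\EE[\widetilde X_k\widetilde X_l]\leq2\kappa_0\,\EE[\widetilde X_kV_l]$, and hence
\[
\EE\widetilde X^2\leq M\,\EE\widetilde X+4\kappa_0\,\EE[\widetilde XV]\leq(M+C)\,(\EE\widetilde X^2)^{1/2}.
\]
Thus $\EE\widetilde X^2\leq(M+C)^2$. The Paley--Zygmund inequality now gives
\[
\PP(\widetilde X\geq c_2/2)\geq\frac{c_2^2}{4(M+C)^2},
\]
which proves \eqref{block}. \qed

\end{document}
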